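\documentclass{amsart}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ol}{\overline}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{Non-hyperbolic automatic groups contain quasi-flats}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gersten asked whether an automatic group which is not hyperbolic must contain $\ZZ+\ZZ$.
We prove the geometric form of this statement, with no assumption on the automatic structure:
an automatic group is hyperbolic if and only if the Euclidean plane does not embed in it quasi-isometrically.
The plane is assembled from what we call ``straight tracks''.
As applications, we show that a non-hyperbolic automatic group contains periodic flat strips of every width,
and that it has a $\ZZ+\ZZ$ subgroup unless it contains continuum many essentially different quasi-flats.
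\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

What can prevent an automatic group from being hyperbolic?
A $\ZZ+\ZZ$ subgroup does so, and a problem of Gersten asks whether this is the only obstruction.
(See \cite{NTY}, and \cite[(H8)]{BMS} for the biautomatic version.)
The problem has two halves.
The first is to find a plane in the Cayley graph, and the second is to make such a plane periodic.
For groups acting geometrically on CAT(0) spaces, the first half is the Flat Plane Theorem of Eberlein, Gromov and Bridson \cite[III.H.1.5]{BH}.
The second half is the flat closing problem, to which Martelli has given a counterexample \cite{Martelli}.
In this paper we settle the first half for all automatic groups.

We summarize the earlier work.
Papasoglu \cite{Pap98} found quasi-isometrically embedded planes in non-hyperbolic semihyperbolic groups,
and Descombes and Lang \cite{DL} extended the Flat Plane Theorem to spaces with convex geodesic bicombings.
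These results use paths which depend in a controlled way on both endpoints.
An automatic structure controls only one endpoint, and it satisfies no convexity inequality.
The closest result to ours is due to Nakagawa, Tamura and Yamashita \cite{NTY}.
For a non-hyperbolic group with a geodesic, prefix closed automatic structure with uniqueness,
they found ``$n$-tracks of length $n$'', that is, $n$ disjoint segments of accepted paths, each running close to the next.
Disjointness does not keep such a family from folding up, so their tracks need not look like squares in the word metric.
For the periodicity of flats in special classes of groups, see \cite{CH, SW, NTY, AH}.

A \emph{quasi-flat} is a quasi-isometric embedding of $\ZZ^2$.
Our main result is the following flat plane theorem.

\medskip
\noindent{\bf Theorem \ref{thm:flat}.}
{\it An automatic group is hyperbolic if and only if it contains no quasi-flat.}
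\medskip

We do not decide Gersten's problem itself, but we obtain two results on its second half.
Theorem~\ref{thm:strip} shows that one of the two directions can always be made periodic, on strips of any width.
Both directions can be made periodic when quasi-flats are scarce:

\medskip
\noindent{\bf Theorem \ref{thm:closing}.}
{\it Let $G$ be an automatic group which is not hyperbolic.
Then $G$ contains $\ZZ+\ZZ$ as a subgroup,
or it contains continuum many quasi-flats whose images are pairwise at infinite Hausdorff distance.}
\medskip

This is an analogue of the periodicity of isolated flats in CAT(0) spaces \cite{HK}.

Our starting point is the proof in \cite{NTY}, which makes a graph out of the points at a fixed level on a finite family of accepted paths.
We form such graphs from all accepted paths at once.
Then deleting last letters never increases distances.
The nesting of paths that is used here is called coherence in \cite{EW}.
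Since the distances are integers, either some long geodesic survives many deletions unshortened, or all large distances decay exponentially.
The first case produces a plane, and the second produces hyperbolicity.

Section~\ref{sec:prelim} collects the facts we need about automatic and hyperbolic groups.
Straight tracks are defined and constructed in section~\ref{sec:track}.
In section~\ref{sec:flat} we build quasi-flats from them and study their periodicity.

\section{Automatic structures and hyperbolicity}
\label{sec:prelim}

Our references for this section are \cite{ECHLPT} and \cite{BH}.

Let $G$ be a group with a finite generating set $A=A^{-1}$.
We write $\Gamma$ for the Cayley graph, $d$ for the word metric, and $B(r)$ for the ball of radius $r$ about $1$ in $G$.
For a word $w$ over $A$, let $|w|$ be its length and $\ol{w}$ the element it represents.
Let $w(t)$ be its prefix of length $t$, with $w(t)=w$ for $t>|w|$.
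We also regard $w$ as the path in $\Gamma$ with vertices $\ol{w(t)}$.

\begin{definition}\label{def:automatic}
An automatic structure on $G$ is a set $L$ of words over $A$ with the following properties.
\begin{enumerate}
\item $L$ is the language of a deterministic finite state automaton $W$.
\item Every element of $G$ is represented by a word of $L$.
\item There is an integer $k_0\geq 1$ such that $d(\ol{w(t)},\ol{w'(t)})\leq k_0$ for all $t$,
whenever $w,w'\in L$ and $d(\ol{w},\ol{w'})\leq 1$.
\end{enumerate}
A group is automatic if it has an automatic structure.
\end{definition}

This is equivalent to the definition by multiplier automata \cite[Theorem 2.3.5]{ECHLPT}.

\begin{lemma}[Theorem 2.5.1 and Lemma 2.3.9 of \cite{ECHLPT}]\label{lem:unique}
An automatic group has an automatic structure $L$ in which each element has exactly one representative.
For such a structure, $k_0$ can be chosen so that
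$\bigl||w|-|w'|\bigr|\leq k_0$ whenever $w,w'\in L$ and $d(\ol{w},\ol{w'})\leq 1$.
\end{lemma}

The group $G$ is \emph{hyperbolic} if the geodesic triangles of $\Gamma$ are uniformly thin.
We will recognize hyperbolicity by the next criterion.

\begin{theorem}[Papasoglu \cite{Pap95}]\label{thm:pap}
Suppose that there is a constant $M$ such that $d(\ol{b(t)},\ol{b'(t)})\leq M$ for all $t$,
whenever $b$ and $b'$ are geodesic words with $d(\ol{b},\ol{b'})\leq 1$.
Then $G$ is hyperbolic.
\end{theorem}

By \cite[Theorem 3.2.2]{ECHLPT}, the hypothesis says that $G$ is strongly geodesically automatic, which is the wording of \cite{Pap95}.

For $p=(i,j)\in\ZZ^2$ put $\|p\|=|i|+|j|$.

\begin{definition}
Let $C\geq 1$.
A map $f$ from a subset of $\ZZ^2$ to $G$ is a $C$-quasi-isometric embedding if
\[
 \frac1C\|p-q\|-C\ \leq\ d(f(p),f(q))\ \leq\ C\|p-q\|
\]
for all $p,q$ in its domain.
It is a $C$-quasi-flat if its domain is $\ZZ^2$.
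A quasi-flat is a $C$-quasi-flat for some $C$.
\end{definition}

A hyperbolic group contains no quasi-flat \cite[III.H.1.9]{BH}.

\section{Existence of straight tracks in non-hyperbolic automatic groups}
\label{sec:track}

Throughout this section $G$ is an automatic group, and $L$, $W$ and $k_0$ are as in Lemma~\ref{lem:unique}.
We do not assume that $L$ is geodesic or prefix closed.
Let $P$ be the set of all prefixes of words of $L$, and let $P_m$ be the set of words of length $m$ in $P$.
Different words of $P$ may represent the same element, and it is important that we do not identify them.
We call $x,y\in P$ \emph{neighbors} if $d(\ol{x},\ol{y})\leq 1$.

\begin{lemma}\label{lem:neighbor}
There is an integer $k\geq k_0$ such that any neighbors $x,y$ satisfy
$\bigl||x|-|y|\bigr|\leq k$, and $d(\ol{x(t)},\ol{y(t)})\leq k$ for all $t\leq\min(|x|,|y|)$.
\end{lemma}

\begin{proof}
Let $N$ be the number of states of $W$.
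By appending at most $N$ letters to each, we can extend $x$ and $y$ to words $w,w'\in L$.
Then $d(\ol{w},\ol{w'})\leq 2N+1$.
Apply Definition~\ref{def:automatic}(3) and Lemma~\ref{lem:unique} to the representatives of consecutive vertices on a geodesic from $\ol{w}$ to $\ol{w'}$.
We find that $\bigl||w|-|w'|\bigr|$ and all the distances $d(\ol{w(t)},\ol{w'(t)})$ are at most $(2N+1)k_0$.
So we can take $k=(2N+1)k_0+N$.
\end{proof}

We fix this $k$ from now on.

\begin{definition}\label{def:level}
The level graph $\Lambda_m$ has vertex set $P_m$.
Distinct vertices $u,v$ are joined by an edge if there are neighbors $x,y\in P$, both of length at least $m$, with $x(m)=u$ and $y(m)=v$.
For $u,v\in P_m$, we write $\delta(u,v)\in\{0,1,2,\dots,\infty\}$ for their distance in $\Lambda_m$.
\end{definition}

Thus two words are joined when they can be continued to neighbors, however long the continuations may be.
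This is what makes the first assertion below hold with no multiplicative or additive error.

\begin{lemma}\label{lem:level}
The level graphs have the following properties.
\begin{enumerate}
\item If $u,v\in P_m$ and $0\leq t\leq m$, then $\delta(u(t),v(t))\leq\delta(u,v)$.
\item If $u,v\in P_m$, then $d(\ol{u},\ol{v})\leq k\,\delta(u,v)$.
\item If $x_0,\dots,x_r\in P$ all have length at least $m$, and consecutive terms are neighbors,
then $\delta(x_0(m),x_r(m))\leq r$.
\item Let $x,y\in P$ and $r=\max(1,d(\ol{x},\ol{y}))$.
Then $\bigl||x|-|y|\bigr|\leq kr$, and $\delta(x(t),y(t))\leq r$ for $0\leq t\leq |x|-kr$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that neighbors $x,y$ give an edge between $u$ and $v$ in $\Lambda_m$.
The same neighbors show that $u(t)$ and $v(t)$ are equal or adjacent in $\Lambda_t$,
and Lemma~\ref{lem:neighbor} gives $d(\ol{u},\ol{v})\leq k$.
This proves (1) and (2).
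Assertion (3) is immediate from the definition.

For (4), choose a sequence $x=x_0,\dots,x_r=y$ in $P$ whose consecutive terms are neighbors.
This is possible because $P$ maps onto $G$.
By Lemma~\ref{lem:neighbor}, each $|x_i|$ differs from $|x|$ by at most $kr$.
Now apply (3).
\end{proof}

The next notion is the main tool of the paper.

\begin{definition}\label{def:track}
A straight track of width $n$ and length $T$ is an edge path $u_0,u_1,\dots,u_n$ in some $\Lambda_m$, with $m\geq T$, such that
\[
 \delta\bigl(u_0(m-T),\,u_n(m-T)\bigr)=n .
\]
\end{definition}

By Lemma~\ref{lem:level}(1), the truncations of a straight track are geodesics in all the intermediate level graphs.
In other words,
\begin{equation}\label{eqn:straight}
 \delta(u_i(t),u_{i'}(t))=|i-i'| \qquad\text{for } m-T\leq t\leq m .
\end{equation}

\begin{remark}
If $L$ is prefix closed, then $P=L$, and distinct words of $P$ represent distinct elements.
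In that case the last $n$ edges of the words in a straight track of width $n-1$ and length $n$ form $n$-tracks of length $n$ in the sense of \cite{NTY}.
The new information is the equality~\eqref{eqn:straight}.
\end{remark}

The rest of this section proves the following existence theorem.

\begin{theorem}\label{thm:track}
If $G$ is not hyperbolic, then there are straight tracks of width $n$ and length $T$ for all $n,T\geq 1$.
\end{theorem}

\begin{proof}
Suppose that, for some $D,T\geq 1$, there is no straight track of width $D$ and length $T$.
We show in four steps that $G$ is hyperbolic.

\smallskip
\emph{Step one: large distances in the level graphs decay exponentially.}
Let $u,v\in P_m$, with $m\geq T$ and $s=\delta(u,v)<\infty$.
Cut a shortest path from $u$ to $v$ into $\lfloor s/D\rfloor$ pieces of length $D$ and a remainder.
No piece is a straight track of length $T$.
So, after truncation to level $m-T$, the ends of each piece are at distance at most $D-1$.
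If $s\geq D$, it follows that
\[
 \delta\bigl(u(m-T),v(m-T)\bigr)\ \leq\ s-\lfloor s/D\rfloor\ \leq\ \Bigl(1-\frac1{2D}\Bigr)s .
\]
For $\ell\geq 2$ put $h(\ell)=T\lceil 2D\log\ell\rceil$.
We claim that, for all $n\geq 0$,
\begin{equation}\label{eqn:decay}
 u,v\in P_{n+h(\ell)}\ \text{ and }\ \delta(u,v)\leq\ell
 \quad\Longrightarrow\quad \delta(u(n),v(n))\leq D .
\end{equation}
Indeed, if the conclusion failed, then by Lemma~\ref{lem:level}(1) the distance would exceed $D$ at every level from $n$ to $n+h(\ell)$.
We could then apply the preceding estimate $\lceil 2D\log\ell\rceil$ times and obtain
$\delta(u(n),v(n))\leq\ell\,(1-\frac1{2D})^{2D\log\ell}\leq 1\leq D$, a contradiction.

\smallskip
\emph{Step two: an accepted path cannot be bypassed cheaply.}
Let $w\in L$ and $0\leq n^-\leq n\leq n^+\leq|w|$.
Let $\gamma$ be an edge path in $\Gamma$ from $\ol{w(n^+)}$ to $\ol{w(n^-)}$ with at most $\ell$ edges, where $\ell\geq 2$.
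We claim that
\begin{equation}\label{eqn:log}
 d\bigl(\ol{w(n)},\gamma\bigr)\ \leq\ h(\ell)+k+kD .
\end{equation}

Write $h=h(\ell)$, and note that $h\geq 1$.
If $n^+\leq n+h$, the first vertex of $\gamma$ is close enough.
So assume that $n^+>n+h$.
Choose words $x_0=w(n^+),\,x_1,\dots,x_r=w(n^-)$ in $P$, with $r\leq\ell$, representing the vertices of $\gamma$ in order.
(If $\gamma$ has no edges, take $r=1$.)
Consecutive words are neighbors, and $|x_0|>n+h>|x_r|$.
Let $i$ be the least index with $|x_{i+1}|<n+h$.
Then $x_0,\dots,x_i$ all have length at least $n+h$, and $|x_i|<n+h+k$ by Lemma~\ref{lem:neighbor}.

By Lemma~\ref{lem:level}(3), we have $\delta(w(n+h),x_i(n+h))\leq\ell$.
Hence $\delta(w(n),x_i(n))\leq D$ by \eqref{eqn:decay}, and Lemma~\ref{lem:level}(2) gives
\[
 d\bigl(\ol{w(n)},\ol{x_i}\bigr)\ \leq\ kD+(|x_i|-n)\ \leq\ kD+h+k .
\]
Since $\ol{x_i}$ is a vertex of $\gamma$, this proves \eqref{eqn:log}.

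\smallskip
\emph{Step three: accepted paths stay near geodesics.}
We remove the logarithm as in the usual proof of the stability of quasi-geodesics \cite[III.H.1.7]{BH}.
Let $w\in L$, and let $b$ be a geodesic word with $\ol{b}=\ol{w}$.
Let $R$ be the largest distance from a vertex of $w$ to the path $b$, and suppose that it is attained at $\ol{w(n)}$.
We bound $R$, and we may assume that $R\geq 1$.
Put
\[
 n^+=\min(|w|,\,n+3kR),\qquad n^-=\max(0,\,n-3kR).
\]
Join $\ol{w(n^\pm)}$ to $b$ by a shortest path $\alpha^\pm$, which has length at most $R$.
Let $\gamma$ be the path from $\ol{w(n^+)}$ to $\ol{w(n^-)}$ made of $\alpha^+$, a subpath of $b$, and $\alpha^-$.
The middle part is a geodesic whose ends are at most $6kR+2R$ apart.
So $\gamma$ has at most $(6k+4)R$ edges.

Every vertex of $\gamma$ is at distance at least $R$ from $\ol{w(n)}$.
For the middle part this is the choice of $n$.
If $n^+=|w|$, then $\alpha^+$ is a single vertex of $b$.
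Otherwise $n^+-n=3kR$, so $d(\ol{w(n)},\ol{w(n^+)})\geq 3R$ by Lemma~\ref{lem:level}(4),
and $\alpha^+$ stays at distance at least $2R$ from $\ol{w(n)}$.
The same argument applies to $\alpha^-$.

Now \eqref{eqn:log} gives $R\leq h((6k+4)R)+k+kD$.
The right side grows logarithmically in $R$.
Hence $R\leq R_0$ for a constant $R_0$ depending only on $k$, $D$ and $T$.

\smallskip
\emph{Step four: geodesics fellow travel.}
Let $b,b'$ be geodesic words with $d(\ol{b},\ol{b'})\leq 1$ and $|b|\geq|b'|$.
Let $w,w'\in L$ represent $\ol{b},\ol{b'}$, and put $R_1=R_0+k$.
By step three and Definition~\ref{def:automatic}(3), every vertex of $w$ is within $R_1$ of each of the paths $b$ and $b'$.

Let $0\leq s\leq|b|$.
The distance from $1$ changes by at most one along each edge of $w$, so $w$ has a vertex $g$ with $d(1,g)=s$.
Choose $s'\leq|b|$ with $d(g,\ol{b(s')})\leq R_1$.
Since $b$ is geodesic, $|s-s'|\leq R_1$, and therefore $d(g,\ol{b(s)})\leq 2R_1$.
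In the same way $d(g,\ol{b'(s)})\leq 2R_1$.
Thus $d(\ol{b(s)},\ol{b'(s)})\leq 4R_1$.
For $s>|b|$ this distance is at most $1$.
By Theorem~\ref{thm:pap}, $G$ is hyperbolic.
\end{proof}

\section{Quasi-flats and $\ZZ+\ZZ$ subgroups}
\label{sec:flat}

\subsection{From straight tracks to quasi-flats}

A geodesic in one level graph can be badly distorted in $G$, as a horocycle is in the hyperbolic plane.
Lemma~\ref{lem:level}(4) says that any shortcut in $G$ becomes visible in the level graphs after a delay proportional to its length.
So a straight track which is much longer than it is wide has no such shortcuts near its top.
This gives our main theorem.

\begin{theorem}\label{thm:flat}
An automatic group is hyperbolic if and only if it contains no quasi-flat.
\end{theorem}

\begin{proof}
One direction was recalled in section~\ref{sec:prelim}.
Suppose that $G$ is automatic and not hyperbolic, and keep the notation of section~\ref{sec:track}.
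We construct a map $f:\ZZ^2\to G$ such that
\begin{equation}\label{eqn:qi}
 \frac{\|p-q\|}{k+1}-1\ \leq\ d(f(p),f(q))\ \leq\ k\|p-q\| .
\end{equation}

Fix $n\geq 1$ and put $T=2n+2nk(k+1)$.
By Theorem~\ref{thm:track}, there is a straight track of width $2n$ and length $T$, say in $\Lambda_m$.
Number its words $u_{-n},\dots,u_n$.
For $|i|,|j|\leq n$ put
\[
 x_{i,j}=u_i(m-n+j).
\]
Take two such words $x=x_{i,j}$ and $y=x_{i',j'}$.
By \eqref{eqn:straight} and Lemma~\ref{lem:level}(2),
\[
 d(\ol{x},\ol{y})\leq k|i-i'|+|j-j'| .
\]
In particular, $r=\max(1,d(\ol{x},\ol{y}))$ is at most $2n(k+1)$.
Since $|x|\geq m-2n$, the choice of $T$ gives $m-T\leq|x|-kr$.
So Lemma~\ref{lem:level}(4) and \eqref{eqn:straight} yield
\[
 |j-j'|\leq kr,\qquad
 |i-i'|=\delta\bigl(x(m-T),y(m-T)\bigr)\leq r .
\]
Hence $|i-i'|+|j-j'|\leq(k+1)(d(\ol{x},\ol{y})+1)$.

It follows that the map $f_n(i,j)=\ol{x_{0,0}}^{\,-1}\,\ol{x_{i,j}}$ satisfies \eqref{eqn:qi} on the square $|i|,|j|\leq n$, and that $f_n(0,0)=1$.
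For each $p\in\ZZ^2$, the values $f_n(p)$ lie in the finite set $B(k\|p\|)$.
By a diagonal argument, a subsequence of $(f_n)$ is eventually constant at every point of $\ZZ^2$.
Its limit $f$ satisfies \eqref{eqn:qi}.
\end{proof}

\begin{remark}\label{rem:states}
Passing to a further subsequence, we may assume that for each $j$ the following data are also eventually constant:
the state $s_j$ which $W$ reaches on reading $x_{0,j}$, and the letter $a_j$ with $x_{0,j+1}=x_{0,j}a_j$.
Then $f(0,j+1)=f(0,j)\,a_j$, and $W$ moves from $s_j$ to $s_{j+1}$ on reading $a_j$.
Each $s_j$ can be reached from the initial state, and an accept state can be reached from it.
\end{remark}

\subsection{Periodic strips}

So far the finiteness of $W$ has been used only through Lemmas~\ref{lem:unique} and~\ref{lem:neighbor}.
Using it once more, we can close up the quasi-flat in the direction of the accepted paths, with constants that do not depend on the width.

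\begin{theorem}\label{thm:strip}
Let $G$ be an automatic group which is not hyperbolic.
There is a constant $C$ with the following property.
For every $n\geq 1$, there exist $g\in G$, an integer $\tau\geq 1$, and a $C$-quasi-isometric embedding
$\varphi:\{0,\dots,n\}\times\ZZ\to G$ such that $\varphi(i,j+\tau)=g\,\varphi(i,j)$ for all $i,j$.
\end{theorem}

\begin{proof}
Let $f$, $s_j$ and $a_j$ be as above, and put $M=(4k^2+1)n$.
Define the \emph{pattern} at $j\in\ZZ$ to be the state $s_j$ together with the map
\[
 (i,t)\longmapsto f(0,j)^{-1}f(i,j+t),\qquad 0\leq i\leq n,\quad 0\leq t\leq M .
\]
There are finitely many patterns, so the same one occurs at two places whose difference $\tau$ exceeds $M$.
After shifting $j$ and multiplying $f$ on the left by an element of $G$,
we may assume that these places are $0$ and $\tau$, and that $f(0,0)=1$.
Put $g=f(0,\tau)$, and define
\[
 \varphi(i,t+l\tau)=g^l f(i,t)\qquad(0\leq t<\tau,\ l\in\ZZ).
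\]
Since the two patterns agree, $\varphi(i,t)=f(i,t)$ for $0\leq t\leq\tau+M$.
Hence $\varphi$ satisfies \eqref{eqn:qi} for any two points $(i,j),(i',j')$ with $|j-j'|\leq M$.
In particular it is $k$-Lipschitz.

It remains to bound distances from below when $|j-j'|>M$.
The word $z=a_0a_1\cdots a_{\tau-1}$ labels a loop in $W$ at the state $s_0$.
If $x$ is a word leading to $s_0$, then $xz^l\in P$ for every $l\geq 0$, by Remark~\ref{rem:states}.
The line $j\mapsto\varphi(0,j)$ is labeled by repetitions of $z$.
So Lemma~\ref{lem:level}(4), applied to two prefixes of $xz^l$, gives
$d(\varphi(0,j),\varphi(0,j'))\geq|j-j'|/k-1$.
For $|j-j'|>M$ we conclude that
\[
 d(\varphi(i,j),\varphi(i',j'))\ \geq\ \frac{|j-j'|}{k}-1-2kn\ \geq\ \frac{|j-j'|+n}{2k}-1 .
\]
Thus we can take $C=2k$.
\end{proof}

\subsection{Groups with few quasi-flats}

To close up both directions, we use the structure theorem for sets of small doubling.

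\begin{theorem}[Breuillard--Green--Tao, Corollary 1.7 of \cite{BGT}]\label{thm:bgt}
For every $K\geq 1$ there is an integer $J$ with the following property.
If $X$ is a finite non-empty subset of a group and $|XX|\leq K|X|$,
then $X$ is covered by at most $J$ right cosets of a virtually nilpotent subgroup.
\end{theorem}

We write $d_H$ for the Hausdorff distance between subsets of $G$.
A set $S\subset\ZZ^2$ is \emph{relatively dense} if every point of $\ZZ^2$ is within a bounded distance of $S$.
The next lemma does not use an automatic structure.

\begin{lemma}\label{lem:subgroup}
Let $f$ be a quasi-flat in a finitely generated group $G$, with image $F$.
Suppose that there are a number $r$ and a relatively dense set $S\subset\ZZ^2$ such that
$d_H(f(p)F,F)\leq r$ for all $p\in S$, and suppose that $f(0)=1$.
Then $G$ contains $\ZZ+\ZZ$.
\end{lemma}

\begin{proof}
Let $f$ be a $C$-quasi-flat, and let $e$ be an integer such that every point of $\ZZ^2$ is within $e$ of $S$.
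Put $Q_n=\{p\in\ZZ^2 : \|p\|\leq n\}$ and $X_n=f(S\cap Q_{n+e})$.
The fibers of $f$ have bounded size, so $|X_n|\geq cn^2$ for some $c>0$ and all $n\geq 1$.
An element of $X_nX_n$ lies in $B(2C(n+e))$, and by hypothesis it is within $r$ of some $f(q)$.
This forces $\|q\|\leq C(2C(n+e)+r+C)$.
Hence $|X_nX_n|\leq K|X_n|$ with $K$ independent of $n$.
By Theorem~\ref{thm:bgt}, $X_n$ is covered by $J$ right cosets of a virtually nilpotent subgroup $H_n$, with $J$ independent of $n$.

Since $f(Q_n)\subset X_nB(Ce)$, there are at most $J'=J\,|B(Ce)|$ distinct cosets among the $H_nf(p)$ with $p\in Q_n$.
For adjacent $p,q\in Q_n$, the coset $H_nf(q)$ is obtained from $H_nf(p)$ by right multiplication by an element of $B(C)$.
The set $Q_n$ is connected and $f(0)=1$.
Therefore each of these cosets is reached from $H_n$ in at most $J'$ such moves, and has a representative in $B(\rho)$, where $\rho=CJ'$.
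So there is a map $\nu_n:Q_n\to H_n$ with $\nu_n(0)=1$ and $d(\nu_n(p),f(p))\leq\rho$.

For adjacent $p,q\in Q_n$, the element $\nu_n(p)^{-1}\nu_n(q)$ belongs to $\Sigma_n=H_n\cap B(2\rho+C)$.
There are only finitely many possibilities for $\Sigma_n$.
Choose a set $\Sigma$ which equals $\Sigma_n$ for infinitely many $n$, and let $H$ be the subgroup it generates.
Then $H$ is finitely generated and virtually nilpotent.
Whenever $\Sigma_n=\Sigma$, the ball of radius $n$ in $H$ with respect to $\Sigma$ contains $\nu_n(Q_n)$.
The fibers of $\nu_n$ have size bounded independently of $n$,
so this ball has at least $c'n^2$ elements, for a fixed $c'>0$.
Hence $H$ is neither finite nor virtually $\ZZ$.
Such a finitely generated virtually nilpotent group contains $\ZZ+\ZZ$.
\end{proof}

\begin{theorem}\label{thm:closing}
Let $G$ be an automatic group which is not hyperbolic.
Then $G$ contains $\ZZ+\ZZ$ as a subgroup,
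or it contains continuum many quasi-flats whose images are pairwise at infinite Hausdorff distance.
\end{theorem}

\begin{proof}
Let $\Omega$ be the set of $C$-quasi-flats $f$ with $f(0)=1$, with the topology of pointwise convergence.
It is compact and metrizable, and by Theorem~\ref{thm:flat} it is non-empty for a suitable $C$.
The group $\ZZ^2$ acts on $\Omega$ by the homeomorphisms
\[
 (\sigma_pf)(q)=f(p)^{-1}f(p+q).
\]
Let $Y$ be a minimal non-empty closed invariant subset of $\Omega$.
For an integer $r\geq 0$ put
\[
 E_r=\bigl\{(f,f')\in Y\times Y : d_H(f(\ZZ^2),f'(\ZZ^2))\leq r\bigr\}.
\]
If $d(f(p),f'(q))\leq r$, then $\|q\|\leq C(C\|p\|+r+C)$.
So, for each $p$, the condition that $f(p)$ is within $r$ of the image of $f'$ depends on finitely many values of $f$ and $f'$.
It follows that $E_r$ is closed.

Suppose first that every $E_r$ has empty interior in $Y\times Y$.
Then $Y$ has no isolated points, because $E_0$ contains the diagonal, and $\bigcup_rE_r$ is meager.
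Mycielski's theorem \cite[Theorem 19.1]{Kechris} says that, for a meager relation on a non-empty Polish space without isolated points,
there is a Cantor set no two distinct points of which are related.
This gives the second alternative.

Otherwise, some $E_r$ contains a product $U\times U'$ of non-empty open subsets of $Y$.
The images of any two members of $U$ are then at Hausdorff distance at most $2r$.
Fix $f\in U$, with image $F$, and put $S=\{p\in\ZZ^2 : \sigma_pf\in U\}$.
By minimality and compactness, finitely many translates of $U$ cover $Y$.
Hence $S$ is relatively dense.
The image of $\sigma_pf$ is $f(p)^{-1}F$, so for $p\in S$ we have
\[
 d_H(f(p)F,F)=d_H(F,f(p)^{-1}F)\leq 2r .
\]
By Lemma~\ref{lem:subgroup}, $G$ contains $\ZZ+\ZZ$.
\end{proof}

We end with two questions raised by the proofs.

\begin{question}
Suppose that an asymptotic cone of an automatic group contains a bi-Lipschitz copy of an $n$-cube, with $n\geq 3$.
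Does $\ZZ^n$ embed quasi-isometrically in the group?
\end{question}

\begin{question}
Lemma~\ref{lem:neighbor} says that prefixes of accepted words fellow travel.
Does Theorem~\ref{thm:flat} remain true for groups with a synchronous combing by uniform quasi-geodesics, when this property is not assumed?
\end{question}

\begin{thebibliography}{99}

\bibitem{AH}
P.~Azuelos and M.~Hagen,
\emph{Periodic quasiflats in hierarchically hyperbolic spaces},
arXiv:2608.01513.

\bibitem{BMS}
G.~Baumslag, A.~G.~Myasnikov and V.~Shpilrain,
\emph{Open problems in combinatorial group theory},
online problem list, section ``Hyperbolic and automatic groups''.

\bibitem{BGT}
E.~Breuillard, B.~Green and T.~Tao,
\emph{The structure of approximate groups},
Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{116} (2012), 115--221.

\bibitem{BH}
M.~R.~Bridson and A.~Haefliger,
\emph{Metric spaces of non-positive curvature},
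Springer, Berlin, 1999.

\bibitem{CH}
P.-E.~Caprace and F.~Haglund,
\emph{On geometric flats in the CAT(0) realization of Coxeter groups and Tits buildings},
Canad. J. Math. \textbf{61} (2009), 740--761.

\bibitem{DL}
D.~Descombes and U.~Lang,
\emph{Flats in spaces with convex geodesic bicombings},
Anal. Geom. Metr. Spaces \textbf{4} (2016), 68--84.

\bibitem{EW}
A.~Engel and C.~Wulff,
\emph{Coronas for properly combable spaces},
J. Topol. Anal. \textbf{15} (2023).

\bibitem{ECHLPT}
D.~B.~A.~Epstein, J.~W.~Cannon, D.~F.~Holt, S.~V.~F.~Levy, M.~S.~Paterson and W.~P.~Thurston,
\emph{Word processing in groups},
Jones and Bartlett, Boston, 1992.

\bibitem{HK}
G.~C.~Hruska and B.~Kleiner,
\emph{Hadamard spaces with isolated flats},
Geom. Topol. \textbf{9} (2005), 1501--1538.

\bibitem{Kechris}
A.~S.~Kechris,
\emph{Classical descriptive set theory},
Springer, New York, 1995.

\bibitem{Martelli}
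B.~Martelli,
\emph{A 4-dimensional pseudo-Anosov homeomorphism},
preprint, 2025.

\bibitem{NTY}
Y.~Nakagawa, M.~Tamura and Y.~Yamashita,
\emph{Non-hyperbolic automatic groups and groups acting on CAT(0) cube complex},
arXiv:1309.5553.

\bibitem{Pap95}
P.~Papasoglu,
\emph{Strongly geodesically automatic groups are hyperbolic},
Invent. Math. \textbf{121} (1995), 323--334.

\bibitem{Pap98}
P.~Papasoglu,
\emph{Quasi-flats in semihyperbolic groups},
Proc. Amer. Math. Soc. \textbf{126} (1998), 1267--1273.

\bibitem{SW}
M.~Sageev and D.~T.~Wise,
\emph{Periodic flats in CAT(0) cube complexes},
Algebr. Geom. Topol. \textbf{11} (2011), 1793--1820.

\end{thebibliography}

\end{document}
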